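\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\add}{\operatorname{add}\nolimits}
\newcommand{\coh}{\operatorname{coh}\nolimits}
\newcommand{\Hom}{\operatorname{Hom}\nolimits}
\newcommand{\RHom}{\operatorname{RHom}\nolimits}
\newcommand{\End}{\operatorname{End}\nolimits}
\newcommand{\Ext}{\operatorname{Ext}\nolimits}
\newcommand{\Ker}{\operatorname{Ker}\nolimits}
\newcommand{\Coker}{\operatorname{Coker}\nolimits}
\newcommand{\cone}{\operatorname{cone}\nolimits}
\newcommand{\fib}{\operatorname{fib}\nolimits}
\newcommand{\gt}{\operatorname{gt}\nolimits}
\newcommand{\OSpec}{\operatorname{OSpec}\nolimits}
\newcommand{\rdim}{\operatorname{rdim}\nolimits}
\newcommand{\D}{\mathsf D}
\renewcommand{\O}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\bl}{\mathbf l}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
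\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{example}[lem]{Example}

\begin{document}

\title{Mutation of generators and gaps in Orlov spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $d\geq 2$ with nontrivial
canonical bundle. By mutating a standard generator of the derived category of
$X$, we construct a generator of generation time exactly $t$ for every
$t\geq 2d$. Hence the Orlov spectrum of $X$ has finitely many gaps, and they
satisfy the bound predicted by Ballard, Favero and Katzarkov. We apply our
results to surfaces without anticanonical sections, where the spectrum is an
interval, and to birational geometry, where every class contains a variety with
no gap longer than $d-2$.
\end{abstract}

\maketitle

\section*{Introduction}

The generation time of an object $G$ of a triangulated category is the number
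of cones needed to build every object from $G$. For the bounded derived category
of a smooth projective variety $X$ of dimension $d$, the least generation time
is the \emph{Rouquier dimension} $\rdim X$, and it lies between $d$ and $2d$
\cite{Ro}. The set of all finite generation times was introduced by Orlov in
\cite{O} and is now called the \emph{Orlov spectrum} $\OSpec X$. Orlov asked
whether it is an interval of integers \cite[Question 13]{O}. The answer is
positive for the projective line \cite{O} and for elliptic curves in
characteristic zero \cite{BFK}. There is no formal reason for this, since
Ballard, Favero and Katzarkov found gaps in the spectra of singularity
categories \cite{BFK}. They also stated conjectures which predict that a gap in
$\OSpec X$ has length at most $d$, that gaps longer than $d-2$ are birational
invariants, and that such gaps obstruct rationality.

To exclude a gap one has to produce a generator whose generation time is known
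exactly. In this paper we show that, if $d\geq2$ and $\omega_X\not\simeq\O_X$,
then \emph{every integer $t\geq 2d$ belongs to $\OSpec X$}
(Theorem~\ref{main}). So for these varieties there are finitely many gaps, each
of length at most $d-1$. If $H^0(X,\omega_X^{-1})=0$, the bound improves to
$d-2$. This answers Orlov's question for all surfaces without anticanonical
sections, for instance those of general type. It also shows that gaps longer
than $d-2$ cannot give a nontrivial birational invariant. We do not answer
Orlov's question in full: we do not treat varieties with trivial canonical
bundle, and in general we do not decide the values strictly between $\rdim X$
and $2d$.

Our construction resembles Lada's mutation of Auslander generators \cite{L}. There, a
summand of a generator is exchanged for the other end of an almost split
sequence, and the effect on relative syzygies is controlled by showing that
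approximations of the other modules do not need this summand. We exchange
summands along approximation triangles, and we do so repeatedly. The new
generator needs a prescribed number of cones before it can use the maps between
the original summands. The closest earlier work is \cite[Section 3]{BFK}, where
mutations of a semiorthogonal decomposition are used to bound the gaps in a part
of the spectrum. Our mutation functors are given by the formula for the twists
of Seidel and Thomas \cite{ST}, applied to objects that need not be spherical or
exceptional. We also use resolutions of the diagonal as in \cite{BV}, \cite{Ro},
and Ringel's simplification for orthogonal bricks \cite{Ri}.

In Section 1, we recall what we need about generation time. In Section 2, we
describe the mutation and bound the generation time of the result from above. In
Section 3, we choose the data so that this bound is attained. Finally, in
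Section 4, we give the consequences for gaps.

\section{Preliminaries}

In this section we fix the notation and collect three lemmas on generation.

Throughout, $k$ is an algebraically closed field of any characteristic and $X$
is a connected smooth projective variety over $k$ of dimension $d\geq 2$. We
write $\O=\O_X$ and $\omega=\omega_X$, and we fix a very ample line bundle
$\O(1)$. A \emph{bundle} is a locally free coherent sheaf, and a \emph{brick} is
a sheaf with endomorphism ring $k$. We denote by $\add F$ the class of direct
summands of finite direct sums of copies of $F$. We write $\D(X)$ for the
bounded derived category of $\coh X$. Diagrams are taken in its standard
enhancement as a $k$-linear stable $\infty$-category. Thus cones, fibres,
pullbacks and pushouts are the homotopy ones, and they are functorial.

A \emph{multiple} of an object $L$ is an object $L\otimes W$, where $W$ is a
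bounded complex of finite dimensional vector spaces. In other words, it is a
finite direct sum of shifts of $L$. A \emph{tower} of length $N$ is a diagram
\[0=D_0\to D_1\to\cdots\to D_N.\]
Its \emph{top} is $D_N$ and its $m$-th \emph{layer} is
$D_m/D_{m-1}=\cone(D_{m-1}\to D_m)$. We denote by $[L_1,\ldots,L_N]$ the class
of direct summands of tops of towers whose $m$-th layer is a multiple of $L_m$,
for all $m$. Allowing direct summands at the intermediate steps gives the same
class \cite[Section 2.2]{BV}. Set $\langle G\rangle_N=[G,\ldots,G]$, with $N$
entries. The \emph{generation time} of $G$ is
\[\gt(G)=\inf\{t\mid \langle G\rangle_{t+1}=\D(X)\}.\]
The set of its finite values is $\OSpec X$, and $\rdim X=\min\OSpec X$. A
\emph{gap of length $s$} consists of $s\geq1$ consecutive integers
$a+1,\ldots,a+s$ outside $\OSpec X$, such that $a$ and $a+s+1$ are in
$\OSpec X$.

For an object $L$ we have the exact functor
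\[T_LY=\cone\bigl(L\otimes\RHom(L,Y)\to Y\bigr)\]
and a natural morphism $Y\to T_LY$. A morphism $f$ is an \emph{$L$-ghost} if
$\Hom(L[i],f)=0$ for all $i$. For example, $Y\to T_LY$ is an $L$-ghost. The
following is the usual ghost lemma (see \cite{Ro} or \cite[Section 2]{BFK}),
which holds in any triangulated category.

\begin{lem}\label{ghost}
Let $f_m\colon Y_{m-1}\to Y_m$ be an $L_m$-ghost for $1\leq m\leq N$. If $Y_0$
is in $[L_1,\ldots,L_N]$, then $f_N\cdots f_1=0$.
\end{lem}

All our lower bounds rest on the next well-known consequence.

\begin{lem}\label{local}
Let $x$ be a closed point of an open subset $V\subseteq X$. Consider a tower of
length $d$ in $\D(V)$ whose layers have locally free cohomology sheaves. Then
the skyscraper sheaf $k(x)$ is not a direct summand of its top.
\end{lem}

\begin{proof}
Over the local ring $\O_x$ each layer is a multiple of $\O_x$. The elements of
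$\Ext^1_{\O_x}(k,k)$ are $\O_x$-ghosts, and the product of the $d$ elements of a
basis is nonzero. Now apply Lemma \ref{ghost}.
\end{proof}

Serre duality allows us to move the first layer to the end.

\begin{lem}\label{rotation}
If $\D(X)=[L_1,\ldots,L_N]$, then $\D(X)=[L_2,\ldots,L_N,L_1\otimes\omega]$.
\end{lem}

\begin{proof}
Let $Y$ be in $\D(X)$ and let $g\colon Y'\to Y$ be the fibre of the coevaluation
\[Y\to L'=(L_1\otimes\omega)\otimes\RHom(Y,L_1\otimes\omega)^*.\]
Then $\Hom(g,L_1\otimes\omega[i])=0$ for all $i$, so $g$ is an $L_1$-ghost by
Serre duality. Let $h\colon Y\to Y''=T_{L_N}\cdots T_{L_2}Y$ be the natural
morphism. Its fibre is in $[L_2,\ldots,L_N]$. By Lemma \ref{ghost} we have
$hg=0$, so $h$ factors through $L'$. Hence $Y$ is a direct summand of
$Y\times_{Y''}L'$, and the triangle $\fib h\to Y\times_{Y''}L'\to L'$ proves the
claim.
\end{proof}

\section{Mutation of generators}

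In this section we replace summands $A$ of a generator by objects $T_LA$, while
keeping $L$ as a summand. We call this \emph{mutation through $L$}. The first
lemma says that mutation exchanges the order of two layers.

\begin{lem}\label{exchange}
Let $Y\to Y'$ be a morphism whose cone is a multiple of $L$. Then $Y\to T_LY$
factors through a morphism $Y'\to T_LY$ whose fibre is a multiple of $L$.
\end{lem}

\begin{proof}
Write $Y'=\cone(L\otimes W\to Y)$. By adjunction, $L\otimes W\to Y$ is the
composite of $L\otimes w$ and the evaluation, for some
$w\colon W\to\RHom(L,Y)$. The induced morphism $Y'\to T_LY$ has fibre
$L\otimes\cone w$.
\end{proof}

Mutating a whole generator costs at most one cone.

\begin{lem}\label{step}
For all objects $G$ and $L$ we have $\gt(L\oplus T_LG)\leq\gt(G)+1$.
\end{lem}

\begin{proof}
If $Y$ is in $\langle G\rangle_N$, then $T_LY$ is in $\langle T_LG\rangle_N$,
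and the fibre of $Y\to T_LY$ is a multiple of $L$.
\end{proof}

We want to mutate different summands a different number of times. Fix objects
$A_0,\ldots,A_d$ and integers $1\leq p_0<\cdots<p_d=N$. Set $n=N-d-1$ and let
$q_1<\cdots<q_n$ be the remaining elements of $\{1,\ldots,N\}$. The number of
those $q_l$ which are smaller than $p_j$ is
\[n_j=p_j-j-1.\]
With this notation we have the following lemma.

\begin{lem}\label{tower}
Let $D_\bullet$ be a tower of length $N$ whose layer $p_j$ is $A_j\otimes W_j$,
for $0\leq j\leq d$, and whose other layers are zero. Let
$D_N=E_0\to E_1\to\cdots\to E_n$ be morphisms such that $E_l/E_{l-1}$ is a
multiple of an object $L_l$. Then there is a morphism of towers
$D_\bullet\to D'_\bullet$ with the following properties.
\begin{enumerate}
\item[(a)] On the tops it is $E_0\to E_n$.
\item[(b)] The layer $q_l$ of $D'_\bullet$ is a multiple of $L_l$.
\item[(c)] On the layer $p_j$ it is the natural morphism
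$A_j\to T_{L_{n_j}}\cdots T_{L_1}A_j$, tensored with $W_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $q=q_1$ and $T=T_{L_1}$, and set $S_m=D_m/D_q$ for $m\geq q$. By Lemma
\ref{exchange}, the morphism $S_N\to TS_N$ factors through a morphism
$E_1/D_q\to TS_N$ whose fibre is a multiple of $L_1$. Define
\[D^1_m=D_m\quad(m<q),\qquad D^1_m=E_1\times_{TS_N}TS_m\quad(m\geq q).\]
This is a tower with top $E_1$. The morphisms $D_m\to E_1$ and
$D_m\to S_m\to TS_m$ give a morphism of towers $D_\bullet\to D^1_\bullet$. Since
$D_{q-1}\simeq D_q$, the layer $q$ of $D^1_\bullet$ is the fibre of
$E_1/D_q\to TS_N$. For $m>q$ the layer $m$ is $T(D_m/D_{m-1})$, and the induced
morphism of layers is the natural one. In particular the layers
$q_2,\ldots,q_n$ are still zero. So we can repeat the construction with
$D^1_\bullet$, $q_2$ and $E_1\to E_2$. After $n$ steps we obtain $D'_\bullet$.
\end{proof}

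We can now prove the main result of this section. It combines two independent
sequences of mutations at the cost of one.

\begin{thm}\label{upper}
Assume that $\D(X)=[A_0,\ldots,A_d,L_1,\ldots,L_n]$, and let $B_1,\ldots,B_n$ be
any objects. Let $G_j$ be the pushout of
\[T_{B_{n_j}}\cdots T_{B_1}A_j\longleftarrow A_j\longrightarrow
T_{L_{n_j}}\cdots T_{L_1}A_j,\]
and set $G=\bigoplus_{j=0}^dG_j\oplus\bigoplus_{l=1}^n(B_l\oplus L_l)$. Then
$\gt(G)\leq N-1$.
\end{thm}

\begin{proof}
Any object is a direct summand of the top $E_n$ of a tower whose layers are
multiples of $A_0,\ldots,A_d,L_1,\ldots,L_n$. By inserting identity morphisms in
the first $d+1$ steps, we get data $D_\bullet$ and $E_0\to\cdots\to E_n$ as in
Lemma \ref{tower}, and hence a morphism $D_\bullet\to D'_\bullet$. Apply the
same lemma to $D_\bullet$, the objects $B_l$ and the constant sequence
$D_N=\cdots=D_N$. This gives a morphism $D_\bullet\to D''_\bullet$ which is the
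identity on the tops.

The termwise pushout of $D''_\bullet\leftarrow D_\bullet\to D'_\bullet$ is a
tower of length $N$ with top $E_n$, and its layers are the pushouts of the
layers. So its layer $p_j$ is $G_j\otimes W_j$, and its layer $q_l$ is the
direct sum of a multiple of $B_l$ and a multiple of $L_l$. Hence $E_n$ is in
$\langle G\rangle_N$.
\end{proof}

\section{Varieties with nontrivial canonical bundle}

In this section we assume that $\omega\not\simeq\O$, and we choose the objects
in Theorem \ref{upper} so that equality holds. Since $\omega$ and $\omega^{-1}$
cannot both have nonzero sections, we are in at least one of the cases
\[\text{(I)}\quad H^0(X,\omega^{-1})=0,\qquad\qquad
\text{(II)}\quad H^0(X,\omega)=0.\]
We fix a case that holds. We also fix sections $x_0,\ldots,x_d$ of $\O(1)$
without common zeros. They define a finite surjective morphism
$\rho\colon X\to\mathbb P^d$. For a bundle $F$ we write
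$F^{\pm}=F\otimes(\omega^{-1}\oplus\O\oplus\omega)$.

We begin with the bundles through which we mutate.

\begin{lem}\label{adapted}
For every bundle $F$ there is a bundle $B$ such that:
\begin{enumerate}
\item[(a)] $B$ is a brick, $\Hom(F,B)=0$, and $\Ext^i(B,F)=0$ for $i\neq1$;
\item[(b)] the functor $\Ext^1(B,-)$ is faithful on $\add F$;
\item[(c)] in case \textup{(I)}, $\Hom(B\otimes\omega,B)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $u$ such that, for all $m\geq u$, the bundle $F(m)$ is globally generated
without higher cohomology and $H^0(F^\vee(-m))=H^1(F^\vee(-m))=0$. The last
condition uses $d\geq2$. For $v\gg0$ define the bundle $B$ by
\[0\to\O(-u-v)\xrightarrow{(x_0^v,\ldots,x_d^v)}\O(-u)^{d+1}\to B\to0.\]
Then $\Hom(F,B)=0$ and $\Ext^i(B,F)=0$ for $i\geq2$. Moreover $\Hom(B,F)$ and
$\Ext^1(B,F)$ are the kernel and the cokernel of
\[\mu\colon H^0(F(u))^{d+1}\to H^0(F(u+v)).\]
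The torsion-free sheaf $\rho_*F(u)$ embeds in a direct sum of copies of some
$\O_{\mathbb P^d}(c)$. There is no nontrivial relation $\sum x_i^vh_i=0$ between
forms $h_i$ of degree $c<v$, so $\mu$ is injective.

Since $H^1(\O(-v))=0$, an endomorphism of $B$ lifts to a constant matrix which
has $(x_0^v,\ldots,x_d^v)$ as an eigenvector. The $x_i^v$ are linearly
independent, so the matrix is scalar. This proves (a).

For (b), it is enough to consider a nonzero $\varphi$ in $\End F$. Choose $s$ in
$H^0(F(u))$ with $\varphi(s)\neq0$. The space $\varphi(s)H^0(\O(v))$ has
dimension $h^0(\O(v))$. If $h^0(\O(v))>(d+1)h^0(F(u))$, which is a condition
independent of $\varphi$, this space is not contained in the image of $\mu$. So
$\Ext^1(B,\varphi)\neq0$.

In case (I), both $H^0(\omega^{-1})$ and $H^1(\omega^{-1}(-v))$ vanish, so
$\Hom(\omega(-u),B)=0$. This gives (c).
\end{proof}

We say that such a bundle $B$ is \emph{adapted} to $F$. For $U$ in $\add F$, the
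object $T_BU$ is then a bundle, namely the universal extension
\[0\to U\to T_BU\to B\otimes\Ext^1(B,U)\to0.\]

\begin{lem}\label{universal}
Let $B$ be adapted to $F^\pm$ and let $U$ and $U'$ be in $\add F$.
\begin{enumerate}
\item[(a)] $\Hom(B,T_BU)=0$ and $\Hom(T_BU,F^\pm)=0$.
\item[(b)] Restriction gives an injection $\Hom(T_BU,T_BU')\to\Hom(U,U')$.
\item[(c)] In case \textup{(I)},
$\Hom((B\oplus T_BU)\otimes\omega,B\oplus T_BU')=0$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\RHom(B,U)=\Ext^1(B,U)[-1]$, and the connecting map from
$\Hom(B,B\otimes\Ext^1(B,U))$ to $\Ext^1(B,U)$ is bijective. So
$\Hom(B,T_BU)=0$. The inclusion $U\to T_BU$ is killed by $\Ext^1(B,-)$. By
faithfulness, any morphism $T_BU\to F^\pm$ vanishes on $U$, and then it is zero
since $\Hom(B,F^\pm)=0$. This proves (a). Part (b) follows from $\Hom(U,B)=0$
and $\Hom(B,T_BU')=0$.

For (c), it is enough to consider morphisms to $B$ and to $U'$. There are no
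nonzero morphisms to $B$ from $B\otimes\omega$ or $U\otimes\omega$. There are
none from $B$ or $T_BU$ to $U'\otimes\omega^{-1}$, which is in $\add F^\pm$.
\end{proof}

Next we choose the objects $A_j$. Let $\pi_1$ and $\pi_2$ be the projections of
$X\times X$. Starting with $K_0=\O_\Delta$, we construct exact sequences
\[0\to K_{j+1}\to A_j\boxtimes C_j\to K_j\to0,\qquad
A_j=\O(-a_j),\quad C_j=\pi_{2*}(K_j\otimes\pi_1^*\O(a_j)),\]
where $0=a_0<a_1<\cdots$ and the morphism to $K_j$ is the evaluation. Thus
$A_0=C_0=\O$. For $j\geq1$ we take $a_j$ so large that the evaluation is
surjective, that $K_j\otimes\pi_1^*\O(a_j)$ has no higher direct images under
$\pi_2$, and that all the sheaves $(R^i\pi_{1*}K_j)(a_j)$ are globally generated
without higher cohomology. By induction $K_j$ is flat over the second factor, so
$C_j$ is a bundle. Set
\[A=A_0\oplus\cdots\oplus A_d,\qquad Q=C_{d+1}^\vee\otimes\omega.\]

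\begin{lem}\label{sections}
In case \textup{(II)} we have $H^0(X,Q)=0$.
\end{lem}

\begin{proof}
By Serre duality it is enough to show that $H^d(C_j)=0$ for all $j$. For $j=0$
this is the assumption. For $j\geq1$, the choice of $a_j$ gives
\[H^i(C_j)=H^i(X\times X,K_j\otimes\pi_1^*\O(a_j))
=H^0((R^i\pi_{1*}K_j)(a_j)).\]
Consider the exact sequence
\[A_j\otimes H^{d-1}(C_j)\to R^{d-1}\pi_{1*}K_j\to R^d\pi_{1*}K_{j+1}
\to A_j\otimes H^d(C_j).\]
Its first map is surjective: for $j\geq1$ it is the evaluation of global
sections, and for $j=0$ its target is zero. So $H^d(C_j)=0$ implies
$R^d\pi_{1*}K_{j+1}=0$, and hence $H^d(C_{j+1})=0$.
\end{proof}

\begin{lem}\label{brick}
There is a bundle $B_0$ which is a brick, contains $Q$ with locally free
quotient, and satisfies $\Hom(B_0,A^\pm)=0$. Moreover
$\Hom(B_0\otimes\omega,B_0)=0$ in case \textup{(I)}, and $H^0(X,B_0)=0$ in case
\textup{(II)}.
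\end{lem}

\begin{proof}
Start with $F=Q\oplus\O(-1)$. Suppose that $F$ has a nonscalar endomorphism
$\varphi$, and let $B$ be adapted to $F\oplus\O$. By faithfulness, $\varphi$ is
not scalar on $\Ext^1(B,F)$. Choose a nonzero class which is not an eigenvector
of $\varphi$, and let $0\to F\to F'\to B\to0$ represent it. Since
$\Hom(F,B)=0=\Hom(B,F')$, restriction embeds $\End F'$ in $\End F$. The chosen
class is an eigenvector of every element of the image, so
$\dim\End F'<\dim\End F$. Also $H^0(F')=H^0(F)$.

After finitely many such steps we may assume that $F$ is a brick. Now take $B$
adapted to $(F\oplus A)^\pm$ and set $B_0=T_BF$. Then $H^0(B_0)=H^0(Q)$, and the
claims follow from Lemmas \ref{universal} and \ref{sections}.
\end{proof}

Let $V\subseteq X$ be the open set where $x_0$ or $x_1$ is nonzero. It is a
union of two affine open sets, so coherent sheaves on $V$ have no cohomology in
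degrees $\geq2$. Its complement has codimension two, so restriction to $V$ does
not change the morphisms between bundles. The next result provides the objects
$L_l$. Only one of them is visible on $V$.

\begin{prop}\label{diagonal}
There are objects $L_1,\ldots,L_d$ such that
\[\D(X)=[A_0,\ldots,A_d,L_1,\ldots,L_d],\]
where $L_1|_V\simeq B_0|_V[-1]$ and $L_l|_V=0$ for $l\geq2$.
\end{prop}

\begin{proof}
Let $P_m$ be the complex $A_m\boxtimes C_m\to\cdots\to A_0\boxtimes C_0$, ending
in degree zero. The cone of $P_{2d}\to\O_\Delta$ is $K_{2d+1}[2d+1]$, and
$X\times X$ is smooth of dimension $2d$. So this morphism has a section
$\sigma\colon\O_\Delta\to P_{2d}$. The complex $P=P_{2d}/P_d$ is the top of a
tower with layers $A_j\boxtimes C_j[j]$, for $d<j\leq2d$.

By duality for the diagonal embedding, for a bundle $C$ there are isomorphisms
\[\Hom_{V\times X}(\O_\Delta,Y\boxtimes C[j])\simeq
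\Hom_V(C^\vee\otimes\omega,Y[j-d]),\]
natural in $Y\in\D(V)$. For $Y=A_j$ and $j\geq d+2$ these groups vanish. Hence,
over $V\times X$, the composite $\O_\Delta\to P_{2d}\to P$ factors through the
first layer $A_{d+1}\boxtimes C_{d+1}[d+1]$. Such a factorization corresponds to
a class $\eta$ in $\Ext^1_V(Q,A_{d+1})$. Since $\Ext^2_V(B_0/Q,A_{d+1})=0$, this
class extends to $B_0$. As $\D(V)$ is a Verdier quotient of $\D(X)$, the
extended class is represented by a morphism $\xi\colon S\to A_{d+1}$ in $\D(X)$
with $S|_V\simeq B_0|_V[-1]$. Let $P'$ be the cone of the composite
\[S\boxtimes C_{d+1}[d+1]\to A_{d+1}\boxtimes C_{d+1}[d+1]\to P.\]
Since $\eta$ factors through $\xi[1]$, the composite $\O_\Delta\to P\to P'$
vanishes over $V\times X$.

Let $\Gamma_e$ be the complex $\O(e)^2\to\O(2e)$, in degrees $0$ and $1$, with
differential $(-x_1^e,x_0^e)$. The morphism $(x_0^e,x_1^e)\colon\O\to\Gamma_e$
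is an isomorphism over $V$, and the colimit of the $\Gamma_e$ is the \v Cech
complex of our cover of $V$. Since $\O_\Delta$ is perfect, it follows that
\[\Hom_{V\times X}(\O_\Delta,P')=\varinjlim_e
\Hom_{X\times X}(\O_\Delta,P'\otimes\pi_1^*\Gamma_e).\]
So, for large $e$, the section $\sigma$ lifts to
\[E=\fib(P_{2d}\to P'\otimes\pi_1^*\Gamma_e).\]
Thus $\O_\Delta$ is a direct summand of $E$.

There is a morphism $P_d\to E$ with cone $\fib(P\to P'\otimes\pi_1^*\Gamma_e)$.
This cone is the top of a tower with layers $L_l\boxtimes C_{d+l}[d+l]$, for
$1\leq l\leq d$, where
\[L_1=\fib(A_{d+1}\to\cone(\xi)\otimes\Gamma_e),\qquad
L_l=\fib(A_{d+l}\to A_{d+l}\otimes\Gamma_e)\quad(l\geq2).\]
These objects have the required restrictions to $V$. Finally, for $Y$ in
$\D(X)$, the functor $R\pi_{1*}(-\otimes^{\mathbf L}\pi_2^*Y)$ sends $\O_\Delta$
to $Y$, and it sends any $L\boxtimes C$ to a multiple of $L$. Applying it to $E$
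completes the proof.
\end{proof}

We now define bundles $B_l$ and $F_{j,l}$, for $0\leq j\leq d$ and $l\geq0$. We
already have $B_0$, and we set $F_{j,0}=A_j$. For $l\geq1$, let $H$ be the
direct sum of all $B_m$ and $F_{j,m}$ with $m<l$. Choose $B_l$ adapted to
$H^\pm$, and set $F_{j,l}=T_{B_l}F_{j,l-1}$. Thus
\[A_j=F_{j,0}\subseteq F_{j,1}\subseteq\cdots,\qquad
F_{j,l}/F_{j,l-1}\in\add B_l.\]

\begin{lem}\label{homs}
The following statements hold on $X$, and hence on $V$.
\begin{enumerate}
\item[(a)] $\Hom(B_m,B_l)=0$ for $m\neq l$, and $\Hom(B_m,F_{j,l})=0$ for all
$m$, $j$ and $l$.
\item[(b)] $\Hom(F_{j,l},B_m)=0$ for $m\neq l$.
\item[(c)] Each $F_{j,l}$ is a brick, and $\Hom(F_{j,l},F_{i,m})=0$ if $l>m$ or
$j<i$.
\item[(d)] In case \textup{(I)},
$\Hom((B_l\oplus F_{j,1})\otimes\omega,B_m\oplus A_i)=0$ for all $l$, $m$ and
all $0\leq i,j\leq d$.
\end{enumerate}
\end{lem}

\begin{proof}
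(a) The first claim, and the second one for $m>l$, hold by adaptedness. For
$m=l$ the second claim is in Lemma \ref{universal}(a) or Lemma \ref{brick}. For
$m<l$ it follows because $F_{j,l}$ is filtered by $F_{j,m}$ and copies of
$B_{m+1},\ldots,B_l$.

(b) This holds by adaptedness for $m>l$, and by Lemma \ref{universal}(a) for
$m<l$.

(c) For $l>m$ use Lemma \ref{universal}(a). For $l\leq m$, part (b) and Lemma
\ref{universal}(b) give
\[\Hom(F_{j,l},F_{i,m})=\Hom(F_{j,l},F_{i,l})\subseteq\Hom(A_j,A_i).\]
The last space is $0$ for $j<i$ and $k$ for $j=i$.

(d) For the source $B_l\otimes\omega$ this follows from Lemmas \ref{adapted} and
\ref{brick}. By Lemma \ref{universal}(a) there are no nonzero morphisms from
$F_{j,1}\otimes\omega$ to $B_0$ or $A_i$. For $m\geq1$ there are none to $B_m$,
since there are none from $A_j\otimes\omega$ or $B_1\otimes\omega$.
\end{proof}

Let $\bl=(l_0\leq\cdots\leq l_d)$ be a sequence of nonnegative integers. We
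denote by $\cC(\bl)$ the class of coherent sheaves on $V$ that have a finite
filtration with factors among the restrictions of
\[B_0,B_1,B_2,\ldots,\qquad F_{0,l_0},\ldots,F_{d,l_d}.\]
We call these the \emph{factors} of $\cC(\bl)$. The class $\cC(\bl)$ consists of
bundles, is closed under extensions, and contains $F_{j,l}$ for $l\geq l_j$. Let
$\bl^-$ be the sequence with entries $\max(l_j-1,0)$, so that
$\cC(\bl)\subseteq\cC(\bl^-)$. We call $\bl$ \emph{admissible} if $l_0\geq1$ in
case (I), and if $l_1\geq1$ in case (II). The next lemma shows that one cone
undoes at most one mutation.

\begin{lem}\label{kernels}
Let $\bl$ be admissible and let $f\colon F\to E$ be a morphism in $\coh V$, with
$F$ in $\cC(\bl)$.
\begin{enumerate}
\item[(a)] If $E$ is in $\add B_0$, then $\Ker f$ and $\Coker f$ are in
$\cC(\bl)$.
\item[(b)] Assume that $E$ is a finite direct sum of bundles $B_m$, and of
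bundles $F_{i,c}$ such that $c\geq l_i-1$ and $c<l_j$ for all $j>i$. Then
$\Ker f$ and $\Coker f$ are in $\cC(\bl^-)$.
\end{enumerate}
\end{lem}

\begin{proof}
For a subsheaf $F'\subseteq F$, let $f'=f|_{F'}$ and let
$f''\colon F/F'\to\Coker f'$ be the induced morphism. Then
$\Coker f=\Coker f''$, and there is an exact sequence
\[0\to\Ker f'\to\Ker f\to\Ker f''\to0.\]
Suppose we want to show, for all $E$ in some class $\cE$, that $\Coker f$ is in
$\cE$ and that $\Ker f$ is in a given extension closed class. By induction on
the length of a filtration, we may then assume that $F$ is one of the factors of
$\cC(\bl)$. We use this reduction three times.

First let $\cE=\add B_0$. By admissibility and Lemmas \ref{homs} and
\ref{brick}, the only factor with a nonzero morphism to $B_0$ is the brick $B_0$
itself. This proves (a).

Next let $\cE$ consist of the finite direct sums of the bundles $B_m$. Morphisms
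in $\cE$ are given by scalar matrices, so their kernels and cokernels are in
$\cE$. Let $F=F_{j,l_j}$. If $l_j=0$, then we are in case (II) with $F=\O$, and
$f=0$. Otherwise, by Lemma \ref{homs}(b), the morphism $f$ factors through
$F_{j,l_j}/F_{j,l_j-1}$, which is in $\cE$. So $\Coker f$ is in $\cE$ and
$\Ker f$ is in $\cC(\bl^-)$.

Now let $E=F_{i,c}$ be as in (b). We claim that $\Ker f$ is in $\cC(\bl)$ and
$\Coker f$ is in $\cC(\bl^-)$. If $c=l_i-1$, then $f=0$ by Lemma \ref{homs}, and
the claim holds. If $c\geq l_i$, let $\cE$ be the class of sheaves filtered by
\[F_{i,l_i},\ B_{l_i+1},\ \ldots,\ B_c.\]
Then $E\in\cE\subseteq\cC(\bl)$. The listed bundles are pairwise orthogonal
bricks. So a nonzero morphism from one of them to an object of $\cE$ is
injective with cokernel in $\cE$, as one sees from the first step of a
filtration that contains the image (compare \cite{Ri}). The other factors of
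$\cC(\bl)$ have no nonzero morphisms to $\cE$. This follows from Lemma
\ref{homs}, since $l_j\leq l_i$ for $j<i$ and $l_j>c$ for $j>i$. The claim is
proved.

Finally, for $f=(f_1,f_2)\colon F\to E_1\oplus E_2$, let $g$ be the restriction
of $f_2$ to $\Ker f_1$. Then $\Ker f=\Ker g$, and $\Coker f$ is an extension of
$\Coker f_1$ by $\Coker g$. So (b) follows by treating the summands $F_{i,c}$
one at a time, and then all the summands $B_m$ together.
\end{proof}

We now fix an integer $N\geq2d+1$ and spread the positions $p_j$ as evenly as
possible. Set
\[\theta=\frac N{d+1},\quad t_0=\theta\quad\text{in case (I)},\qquad
\theta=\frac{N-1}d,\quad t_0=1\quad\text{in case (II)}.\]
In both cases set $t_j=t_0+j\theta$ and $p_j=\lceil t_j\rceil$. Since
$\theta>1$, we have $1\leq p_0<\cdots<p_d=N$. As in Section 2, let
$n_j=p_j-j-1$ and $n=N-d-1$.

For a real number $s$, let $\cT(s)$ be the class of tops of those towers in
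$\D(V)$ whose $m$-th layer $Y_m$ satisfies the following conditions, for all
$m$.
\begin{enumerate}
\item[(i)] If $m\leq s-\theta$, then $Y_m=0$.
\item[(ii)] There is a triangle $E_m\to Y_m\to E'_m$, where $E'_m$ is a multiple
of $B_0$, and $E_m$ is a finite direct sum of shifts of bundles $B_l$ and of
bundles $F_{i,n_i}$ with
\[s-\theta<m-p_i+t_i\leq s.\]
\end{enumerate}

\begin{lem}\label{window}
The cohomology sheaves of an object of $\cT(s)$ are in $\cC(0,\ldots,0)$. In
case \textup{(I)}, if $s<\theta$, they are in $\cC(1,\ldots,1)$.
\end{lem}

\begin{proof}
Let $D_\bullet$ be a tower as above, with top $Y$. Define $\bl(m)$ by
\[l_j(m)=\max\bigl(0,\lceil t_j-j-s+m\rceil\bigr).\]
This is nondecreasing in $j$, and $\bl(m-1)=\bl(m)^-$. We show by descending
induction on $m$ that $Y/D_m$ has its cohomology in $\cC(\bl(m))$. For $m=0$
this gives both statements, since $t_j-j\geq\theta$ in case (I).

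The claim is trivial when $D_m=Y$. Assume that it holds for some $m\geq1$. If
$m\leq s-\theta$, it holds for $m-1$ by (i), so let $m>s-\theta$. Then
$t_j-j-s+m>t_j-j-\theta$. The right hand side is zero for $j=0$ in case (I), and
for $j=1$ in case (II). Hence $\bl(m)$ is admissible.

Suppose that $F_{i,n_i}$ occurs in $E_m$, and set $y=m-p_i+t_i$. Then
\[t_j-j-s+m=n_i+1+(y-s)+(j-i)(\theta-1),\qquad -\theta<y-s\leq0.\]
It follows that $l_i(m)\leq n_i+1$, and that $l_j(m)>n_i$ for $j>i$. So the
cohomology sheaves of $E_m$ satisfy the assumption of Lemma \ref{kernels}(b).

By the octahedral axiom there are triangles
\[E'_m\to Y'\to Y/D_m,\qquad E_m\to Y/D_{m-1}\to Y'.\]
In each of them, a cohomology sheaf of the middle term is an extension of the
kernel of one connecting morphism by the cokernel of another. By Lemma
\ref{kernels}(a), the cohomology of $Y'$ is in $\cC(\bl(m))$. Then, by Lemma
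\ref{kernels}(b), the cohomology of $Y/D_{m-1}$ is in $\cC(\bl(m-1))$.
\end{proof}

With these lemmas in place, we can prove our main theorem.

\begin{thm}\label{main}
Let $X$ be a connected smooth projective variety of dimension $d\geq2$ with
$\omega_X\not\simeq\O_X$. Then every integer $t\geq2d$ is in $\OSpec X$.
\end{thm}

\begin{proof}
Let $N=t+1$ and keep the above notation. We have $n\geq d$. Take
$L_1,\ldots,L_d$ from Proposition \ref{diagonal} and set $L_l=0$ for
$d<l\leq n$. Theorem \ref{upper}, applied with our bundles $B_1,\ldots,B_n$,
gives a generator $G$ with $\gt(G)\leq N-1$. It remains to show that
$\langle G\rangle_{N-1}\neq\D(X)$.

By construction there is a morphism $F_{j,n_j}\to G_j$ whose cone is the top of
a tower with layers multiples of $L_1,\ldots,L_{n_j}$. Over $V$ this cone is a
multiple of $B_0$. So every multiple $Y$ of $G|_V$ lies in a triangle
$E\to Y\to E'$, where $E'$ is a multiple of $B_0$ and $E$ is a direct sum of
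shifts of bundles $B_l$ and $F_{j,n_j}$.

Consider a tower of length $M$ whose layers are multiples of $G|_V$. In its
$m$-th layer, give the summands $F_{j,n_j}$ of $E$ the weight $m-p_j+t_j$, and
give the other summands and $E'$ the weight $m$. All these weights lie in
$(m-1,m]$. Since the summands of $E$ can be taken in any order, we can refine
the tower so that the pieces appear in order of increasing weight. Collecting
the pieces with weights in $(0,\theta]$, $(\theta,2\theta]$ and so on, we obtain
the following.
\begin{enumerate}
\item[$(*)$] If $M\leq d\theta$, then the top of the given tower is also the top
of a tower of length $d$ with layers in
$\cT(\theta),\cT(2\theta),\ldots,\cT(d\theta)$. If $M<\theta$, then the top is
in $\cT(M)$.
\end{enumerate}

Now assume that $\langle G\rangle_{N-1}=\D(X)$, and let $x$ be a closed point of
$V$. In case (II) we have $N-1=d\theta$. By $(*)$ and Lemma \ref{window}, the
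sheaf $k(x)$ is a direct summand of the top of a tower of length $d$ whose
layers have locally free cohomology. This contradicts Lemma \ref{local}.

In case (I), set $a=\lceil\theta\rceil-1$ and $M=N-1-a$. Then $a<\theta$ and
$M\leq d\theta$. Applying Lemma \ref{rotation} $a$ times, we get
\[\D(X)=[\,\underbrace{G,\ldots,G}_{M},
\underbrace{G\otimes\omega,\ldots,G\otimes\omega}_{a}\,].\]
By $(*)$, over $V$ the sheaf $k(x)$ is a direct summand of the top of a tower
with layers $Y_1,\ldots,Y_d,Y'\otimes\omega$, where $Y_c$ is in $\cT(c\theta)$
and $Y'$ is in $\cT(a)$. By Lemma \ref{window}, the cohomology of each $Y_c$ is
in $\cC(0,\ldots,0)$, and that of $Y'$ is in $\cC(1,\ldots,1)$. By Lemma
\ref{homs}(d), the connecting morphism $Y'\otimes\omega\to Y_d[1]$ is zero on
cohomology sheaves. So the last two layers merge into a single layer with
locally free cohomology. This again contradicts Lemma \ref{local}, and the proof
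is complete.
\end{proof}

\section{Applications and examples}

We now turn to gaps. Recall that $d\leq\rdim X\leq2d$ \cite[Section 7]{Ro}.
Ballard, Favero and Katzarkov conjecture that, for every semiorthogonal
decomposition of $\D(X)$, the length of a gap is at most the largest Rouquier
dimension of a component. From this and Orlov's conjecture $\rdim X=d$, they
deduce the bound $d$ \cite[Conjecture 1.11 and Corollary 1.13]{BFK}. Theorem
\ref{main} gives this bound without either conjecture.

\begin{cor}\label{gaps}
If $\omega\not\simeq\O$, then every gap of $\OSpec X$ is contained in
$\{d+1,\ldots,2d-1\}$. In particular it has length at most $d-1$.
\end{cor}

\begin{proof}
An integer in a gap is larger than $\rdim X\geq d$, and it is smaller than $2d$
by Theorem \ref{main}.
\end{proof}

In case (I) we get one more value, by mutating a generator of minimal generation
time.

\begin{prop}\label{next}
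If $H^0(X,\omega^{-1})=0$, then every gap of $\OSpec X$ is contained in
$\{d+2,\ldots,2d-1\}$. In particular it has length at most $d-2$.
\end{prop}

\begin{proof}
By Corollary \ref{gaps}, we may assume that $\rdim X=d$, and we have to show
that $d+1$ is in $\OSpec X$. Start with a generator $G$ such that $\gt(G)=d$. By
Lemma \ref{step}, it is enough to reach a generator of generation time larger
than $d$ by steps of the form $G\mapsto L\oplus T_LG$.

For $L=\O(-m)$ with $m\gg0$, the evaluation $L\otimes\RHom(L,G)\to G$ is
surjective on cohomology sheaves. So the cohomology sheaves of $T_LG$ are
syzygies of those of $G$. After $d$ such steps we may assume that
$H=\bigoplus_iH^i(G)$ is a bundle. Let $B$ be adapted to $H^\pm$ and set
$G'=B\oplus T_BG$. The exact functor $T_B$ sends each $H^i(G)$ to a bundle, so
$H^i(T_BG)=T_BH^i(G)$. By Lemma \ref{universal}(c), an extension of a multiple
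of $G'\otimes\omega$ by a multiple of $G'$ has locally free cohomology.

If $\gt(G')\leq d$, then Lemma \ref{rotation} gives
$\D(X)=[G',\ldots,G',G'\otimes\omega]$, with $d+1$ entries. Merging the last two
layers, we get a contradiction to Lemma \ref{local}. Hence $\gt(G')>d$.
\end{proof}

For $d=2$ there is no room left for a gap, so Orlov's question has a positive
answer.

\begin{cor}\label{surfaces}
Let $X$ be a smooth projective surface with $H^0(X,\omega^{-1})=0$. Then
$\OSpec X$ is the interval of all integers $t\geq\rdim X$.
\end{cor}

The next consequence needs no assumption on the canonical bundle.

\begin{cor}\label{birational}
Every connected smooth projective variety $X$ of dimension $d\geq2$ has a
blow-up $X'$ in finitely many points such that $\OSpec X'$ has no gap longer
than $d-2$.
\end{cor}

\begin{proof}
Choose finitely many points such that no nonzero section of $\omega^{-1}$
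vanishes at all of them. Let $\beta\colon X'\to X$ be their blow-up, with
exceptional divisor $E$. Then $\omega_{X'}^{-1}=\beta^*\omega^{-1}(-(d-1)E)$ has
no nonzero sections, and Proposition \ref{next} applies.
\end{proof}

The conjectures in \cite{BFK} imply that having a gap of length $d-1$ or $d$ is
a birational invariant \cite[Corollary 1.14]{BFK}. By Corollary
\ref{birational}, either this invariance fails, or no smooth projective variety
has such a gap. In neither case do these gaps give a nontrivial birational
invariant.

We illustrate the construction with one example for each case.

\begin{example}
Let $X$ be a surface of general type, so that we are in case (I). For $t=6$ we
have $N=7$ and $\theta=7/3$. Then $(p_0,p_1,p_2)=(3,5,7)$, and the line bundles
$A_0$, $A_1$, $A_2$ are mutated two, three and four times respectively. The
proof of Theorem \ref{upper} gives
\[\D(X)=[B_1\oplus L_1,\ B_2\oplus L_2,\ G_0,\ B_3,\ G_1,\ B_4,\ G_2].\]
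By the proof of Theorem \ref{main}, six layers do not suffice, even if each of
them may use all these objects.
\end{example}

\begin{example}
Let $X$ be a smooth cubic fourfold, which is the test case proposed in
\cite{BFK}. We are in case (II). For $t=10$ we have $\theta=5/2$ and
$(p_0,\ldots,p_4)=(1,4,6,9,11)$, and the summand $G_0=\O$ is not mutated. All
integers $t\geq8$ are in $\OSpec X$, and a gap can only involve the integers
$5$, $6$ and $7$, whether or not $X$ is rational.
\end{example}

In summary, for $\omega\not\simeq\O$, Orlov's question is reduced to at most
$d-1$ integers. Our construction does not reach them in general, because it
needs $d$ free positions for the objects $L_1,\ldots,L_d$. For $\omega\simeq\O$,
Theorem \ref{upper} still applies, but neither of our two lower bounds does. It
would be interesting to know whether the spectrum of a K3 surface or of an
abelian surface has a gap.

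\end{document}
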